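\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dtv}{\mathrm{d}_\mathrm{TV}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}

\begin{document}

\title{Spatial mixing at all temperatures for the four-state\\
Anti-Ferromagnetic Potts Model on $\Z^2$}
\author{Claude}
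\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the anti-ferromagnetic Potts model on $\Z^2$ with $q$ colours, in
which each monochromatic edge has weight $\lambda\in[0,1]$. For $q=4$,
Goldberg, Jalsenius, Martin and Paterson proved uniqueness of the Gibbs
measure and exponential decay of correlations when $\lambda\geq0.262$. We prove
both for every $\lambda\in[0,1]$, with constants independent of $\lambda$. This
includes proper $4$-colourings, and settles the case $q=4$ of a prediction
of Salas and Sokal. It follows that there is strong spatial mixing on squares at
every positive temperature, and a deterministic approximation scheme for the
partition function of any subgraph of $\Z^2$. For $q=5$ we show that, at every
temperature, all Gibbs measures are invariant under permutations of the colours
and have an exponentially decaying two-point function. For $q=3$ we show that
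strong spatial mixing on arbitrary regions fails for small positive $\lambda$.
No machine calculation is used.
\end{abstract}

\section{Introduction and statement of results}

\subsection{The anti-ferromagnetic Potts model}

Fix a set of colours $Q=\{1,\ldots,q\}$ and a parameter
$\lambda=e^{-\beta}\in[0,1]$. An \emph{instance} $I$ consists of a finite
subgraph $G$ of $\Z^2$, together with prescribed colours for some
\emph{pinned} vertices, no two of which are adjacent in $G$. A colouring
$\sigma$ of $G$ that respects the pinned colours has weight
$\lambda^{\mathrm{mon}(\sigma)}$, where $\mathrm{mon}(\sigma)$ counts the
monochromatic edges and $0^0=1$. The total weight is the \emph{partition
function}, and we consider only instances for which it is positive.
Normalising gives the \emph{Gibbs measure} $\pi_I$, whose marginal on a vertex
set $\Lambda$ is written $\pi_{I,\Lambda}$. When $\lambda=0$ the measure is
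uniform on proper colourings. An instance is \emph{free} if nothing is pinned,
and we then identify it with its graph.

The usual example is a finite region $R\subseteq\Z^2$ with a \emph{boundary
configuration} $\calB:\partial R\to Q\cup\{0\}$, where $\partial R$ is the set
of outside neighbours of $R$. Here $G$ consists of the edges meeting $R$,
boundary vertices with the ``free'' value $0$ are deleted, and the remaining
boundary vertices are pinned. We write $\pi_\calB$ for the resulting measure.

Unless stated otherwise, distances and diameters are measured in the
$\ell^\infty$ norm. The ball of radius $r$ about $x$ is $B_r(x)$, and $G[U]$ is
the subgraph of $G$ induced by $U$. Isolated vertices have no effect on the
rest of an instance, so we add them whenever it is convenient.

\subsection{Weak and strong spatial mixing}

\begin{definition}\label{def:mix}
The model has \emph{weak spatial mixing} if there are $C,c>0$ such that
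\[
\dtv(\pi_{\calB,\Lambda},\pi_{\calB',\Lambda})\leq C\sum_{x\in\Lambda}e^{-c\,d(x,\partial R)}
\]
for all finite $R$, all $\Lambda\subseteq R$ and all $\calB,\calB'$. It has
\emph{strong spatial mixing} on a family of regions if there are $C,c>0$ such
that
\[
\dtv(\pi_{\calB,\Lambda},\pi_{\calB',\Lambda})\leq C|\Lambda|e^{-c\,d_R(y,\Lambda)}
\]
whenever $R$ is in the family, $\Lambda\subseteq R$, and $\calB'$ is obtained
from $\calB$ by changing the colour of one vertex $y$. Here $d_R$ is the graph
distance through $R$.
\end{definition}

The definition in~\cite{gjmp} is strong spatial mixing on the family of
\emph{all} finite regions. We will see that the choice of family matters.

\subsection{Uniqueness, rapid mixing and the partition function}

An \emph{infinite-volume Gibbs measure} is a distribution on colourings of
$\Z^2$ (proper ones, if $\lambda=0$) whose conditional law on each finite
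region, given the colours outside, is the corresponding $\pi_\calB$. One exists
by compactness, and weak spatial mixing implies that there is no other.

\emph{Glauber dynamics} repeatedly picks a uniformly random vertex of $R$ and
resamples its colour from the conditional distribution given all other colours.
In two dimensions its behaviour is controlled by a theorem of Martinelli,
Olivieri and Schonmann~\cite{mos} (see also~\cite{martinelli}), which we use in
the following form. Suppose that $\lambda>0$, that the model has weak spatial
mixing, and that boundary configurations take values in $Q$. Then there is
strong spatial mixing on the family of all squares. Moreover, for some $L_0$,
the logarithmic Sobolev constant is bounded uniformly over regions that are
unions of $L_0\times L_0$ squares of a fixed grid. On such a region with $n$
vertices, Glauber dynamics is therefore within distance $\delta$ of
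$\pi_\calB$ after $O(n\log(n/\delta))$ steps.

An \emph{FPTAS} for the partition function is a deterministic algorithm that
computes it to within a factor $1\pm\varepsilon$ in time polynomial in the size
of the instance and in $1/\varepsilon$. An \emph{FPRAS} is the randomised
analogue.

\subsection{Context and statement of results}

The expected picture, described by Salas and Sokal~\cite{ss} and supported by
simulations~\cite{fs}, is that the Gibbs measure is unique and has
exponentially decaying correlations for all $\lambda\in[0,1]$ when $q\geq4$, and
for all $\lambda>0$ when $q=3$. At $\lambda=0$, this was proved for $q\geq7$
in~\cite{ss} (see~\cite{gmp} for a proof by hand), and for $q=6$ by Achlioptas,
Molloy, Moore and Van Bussel~\cite{ammv}. Goldberg, Jalsenius, Martin and
Paterson obtained the following result by a machine-assisted recursive
coupling.

\begin{proposition}[\cite{gjmp}]\label{prop:known}
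There is strong spatial mixing on all regions, and hence a unique
infinite-volume Gibbs measure, if
\begin{enumerate}
\item $q\geq6$ and $\lambda\geq0$,
\item $q=5$ and $\lambda\geq0.127$,
\item $q=4$ and $\lambda\geq0.262$, or
\item $q=3$ and $\lambda\geq0.393$.
\end{enumerate}
\end{proposition}

Those authors add that longer computations, reported in the thesis of
Jalsenius, lower the last three thresholds. For $q=4$, no method that proves
strong spatial mixing on all regions can reach $\lambda=0$, by
Proposition~\ref{prop:false} below.

The closest recent work is by Platnick and Randall~\cite{pr}. They give an FPRAS
for the number of $4$-colourings of a bipartite planar graph, and a
machine-assisted proof of rapid mixing for $5$-colourings of rectangles. These
theorems are algorithmic and concern $\lambda=0$ with a free boundary. Recent
bounds for general graphs, such as that of Yang~\cite{yang}, need large degree.

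Our main theorem covers the whole range of $\lambda$ for $q=4$.

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ with the following property. Let $q=4$ and
$\lambda\in[0,1]$. Let $I,I'$ be instances with graphs $G,G'$, and let
$\Lambda$ be a set of vertices of both graphs. For $x\in\Lambda$, let $d(x)$ be
the distance from $x$ to the nearest vertex that is pinned in either instance,
or is an endpoint of an edge lying in only one of $G$ and $G'$. Then
\[
\dtv(\pi_{I,\Lambda},\pi_{I',\Lambda})\leq C\sum_{x\in\Lambda}e^{-c\,d(x)}.
\]
\end{theorem}

\begin{corollary}\label{cor:four}
Let $q=4$.
\begin{enumerate}
\item For every $\lambda\in[0,1]$ there is weak spatial mixing. The
infinite-volume Gibbs measure is unique, and its correlations decay
exponentially at a rate independent of $\lambda$.
\item For every $\lambda\in(0,1]$, and boundary configurations with values in
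$Q$, there is strong spatial mixing on squares. Glauber dynamics mixes in
$O(n\log(n/\delta))$ steps on unions of squares of a sufficiently coarse grid.
\item For every rational $\lambda\in[0,1]$ there is an FPTAS for the partition
function of free instances. In particular, there is one for counting the proper
$4$-colourings of any finite subgraph of $\Z^2$.
\end{enumerate}
\end{corollary}

Because the theorem allows arbitrary subgraphs, it also gives information about
five colours.

\begin{corollary}\label{cor:five}
Let $q\geq4$ and $\lambda\in[0,1]$. Every infinite-volume Gibbs measure $\mu$ is
invariant under all permutations of $Q$, and satisfies
$|\mu(\sigma_x=\sigma_y)-1/q|\leq Ce^{-c\,d(x,y)}$ for all $x\neq y$.
\end{corollary}

In~\cite{gjmp} the expected picture is formulated as strong spatial mixing on
all regions. In that form it is false. The failure for $q=4$ is elementary, and
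the failure for $q=3$ occurs at positive temperature.

\begin{proposition}\label{prop:false}
Strong spatial mixing on all regions fails for $q=4$ and $\lambda=0$. It also
fails for $q=3$ and all sufficiently small $\lambda>0$.
\end{proposition}

We do not prove the whole of the expected picture. Uniqueness remains open for
$q=5$ and $q=3$ at small $\lambda$: our construction groups the colours into
pairs, which is impossible when $q$ is odd. We also do not decide whether
part~(ii) of Corollary~\ref{cor:four} extends to all regions.

\subsection{The method and its sources}

Section~\ref{sec:rep} represents the four-state model with a free boundary by a
random edge set $H$. The law of $H$ is the random-cluster measure of the
\emph{critical ferromagnetic} four-state Potts model, multiplied by a
decreasing function. Section~\ref{sec:free} shows that this function makes $H$
strictly subcritical, even at $\lambda=0$, and couples two free instances.
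Section~\ref{sec:pinned} deals with pinned vertices, for which the comparison is
not available.

Several ingredients are borrowed. The Ising model hidden in a pair of colours
is due to Wang, Swendsen and Koteck\'y~\cite{wsk}, and the words ``hue'' and
``shade'' come from~\cite{pr}. We use the Edwards--Sokal coupling~\cite{es} and
its relation to random even subgraphs~\cite{gj}. Newman~\cite{newman} compared
frustrated Ising models with ferromagnets by means of a decreasing density. The
coupling in Section~\ref{sec:free} is a form of disagreement
percolation~\cite{bm}, and its comparison of nearby edges follows the strategy
of Bezuidenhout, Grimmett and Kesten~\cite{bgk}. The idea that a planar
boundary can force only boundedly many long crossings appears, for
ferromagnets, in~\cite{cdiv}.

\section{A graphical representation}\label{sec:rep}

From here until Section~\ref{sec:cor}, $q=4$. All constants are absolute. A
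\emph{cluster} of an edge set is one of its connected components, isolated
vertices included. An edge set is \emph{even} if all of its degrees are even.

\subsection{Two random edge sets}

Identify the colour of $v$ with a pair $(h_v,s_v)\in\{\pm1\}^2$, its \emph{hue}
and \emph{shade}. Put $\tau_v=s_v$ on even vertices and $\tau_v=-s_v$ on odd
vertices. An edge $vw$ is \emph{same-hue} if $h_v=h_w$, and \emph{mixed}
otherwise. It is monochromatic exactly when it is same-hue and
$\tau_v\neq\tau_w$. Set
\[
a=\frac{1-\lambda}{2}\leq\frac12 .
\]

Given an instance, draw $\sigma$ from $\pi_I$. Independently of $\sigma$ and of
each other, draw the following variables:
\begin{itemize}
\item for each edge $e$, bits $X_e$ and $Y_e$ with means $1-\lambda$ and $a$;
\item for each finite connected subgraph $S$ of $\Z^2$, a uniformly random even
subset $\eta_S$ of its edges.
\end{itemize}
Let $\omega$ be the set of same-hue, non-monochromatic edges of $G$ with
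$X_e=1$. Let $H$ consist of the mixed edges of $G$ with $Y_e=1$, together with
$\eta_S$ for every cluster $S$ of $\omega$. We call $(h,\omega,H)$ the
\emph{triple}.

The joint weight of $(\sigma,\omega)$ is a product over edges. An edge $vw$
contributes
\begin{equation}\label{eq:es}
\begin{cases}
(1-\lambda)\mathbf1[\tau_v=\tau_w]&\text{if it is same-hue and in $\omega$,}\\
\lambda&\text{if it is same-hue and not in $\omega$,}\\
1&\text{if it is mixed.}
\end{cases}
\end{equation}
Suppose that the instance is free, with $G=(V,E)$. Given the triple, $\tau$
then takes an independent uniform value on each cluster of $\omega$. If there
are $k(\omega)$ clusters, summing over $\tau$ gives a factor $2^{k(\omega)}$. The
number of even subsets of $\omega$ is $2^{|\omega|-|V|+k(\omega)}$, so the
factor $2^{k(\omega)}$ cancels. The probability of a triple is therefore
proportional to
\begin{equation}\label{eq:triple}
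\mathbf1[\text{the same-hue edges of $H$ form an even subset of $\omega$}]\;
\prod_{e\in\omega\cup H}a\prod_{\substack{e\notin\omega\\ \text{same-hue}}}\lambda
\prod_{\substack{e\notin H\\ \text{mixed}}}(1-a).
\end{equation}
We call this the \emph{free law} of $G$. Since $a+\lambda=1-a$, an edge outside
$H$ has total weight $1-a$ \emph{whatever the hues of its endpoints}. In
particular, $(h,H)$ has weight
\begin{equation}\label{eq:hH}
a^{|H|}(1-a)^{|E\setminus H|}\,\mathbf1[\text{the same-hue edges of $H$ form an even set}].
\end{equation}

\begin{lemma}\label{lem:markov}
Consider a free instance $G$.
\begin{enumerate}
\item Let $U\subseteq V$. Condition on the restriction of $H$ to the edges not in
$G[U]$, and suppose that no edge of $H$ joins $U$ to its complement. Then the
triple on $G[U]$ has the free law of $G[U]$. This remains true if
\eqref{eq:triple} is multiplied by a function of the hues outside $U$.
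\item For all $v,w$ we have
$\Pr(v\leftrightarrow w\text{ in }\omega)\leq\Pr(v\leftrightarrow w\text{ in }H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), sum over the state in $\omega$ of each edge leaving $U$. Each such edge
gives the constant $1-a$, and the rest of \eqref{eq:triple} factorises.

For (ii), the left-hand side equals $\E[\tau_v\tau_w]=|\E[s_vs_w]|$. Exchanging
hue and shade is a permutation of the colours, so this equals $|\E[h_vh_w]|$.
Reversing all hues on one cluster of $H$ preserves \eqref{eq:hH}. Hence
$\E[h_vh_w\mid H]=0$ unless $v$ and $w$ lie in the same cluster.
\end{proof}

\subsection{The weight of an edge set}

For $e=vw$ put $K_e=1-2\cdot\mathbf1[\sigma_v=\sigma_w]$, so that the Potts
weight of $e$ is $1-a+aK_e$. For a finite edge set $H$ define
\[
z(H)=\E_0\prod_{e\in H}K_e,
\]
where under $\E_0$ the colours are independent and uniform. (Up to
normalisation this is the Tutte polynomial of $H$ at $(-1,-1)$, which was
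evaluated by Rosenstiehl and Read~\cite{rr}. We do not need their formula.) We
have $K_e=1$ on a mixed edge and $K_e=\tau_v\tau_w$ on a same-hue edge, so
\begin{equation}\label{eq:pos}
\E_0\Big[\prod_{e\in H}K_e\;\Big|\;h\Big]=\mathbf1[\text{the same-hue edges of $H$ form an even set}]\geq0 .
\end{equation}
By \eqref{eq:hH}, the law $\rho_G$ of $H$ in a free instance is given by
\[
\rho_G(H)\propto t^{|H|}z(H)\quad(H\subseteq E),\qquad t=\frac a{1-a}\leq1 .
\]

\begin{lemma}\label{lem:ratio}
Let $e=vw\notin H$.
\begin{enumerate}
\item If $v$ and $w$ lie in different clusters of $H$, then $z(H+e)=z(H)/2$.
\item In all cases $z(H+e)\leq2z(H)$.
\item If $H_1$ and $H_2$ share at most one vertex, then
$z(H_1\cup H_2)=z(H_1)z(H_2)$.
\item If $N$ consists of the seven edges of two adjacent faces, then
$z(N)=1/32$.
\end{enumerate}
\end{lemma}

\begin{proof}
By colour symmetry, $\E_0[\mathbf1[\sigma_v=i,\sigma_w=j]\prod_{f\in H}K_f]$
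takes one value $\alpha$ when $i=j$ and one value $\alpha'$ when $i\neq j$.
Thus
\[
z(H)=4\alpha+12\alpha',\qquad z(H+e)=-4\alpha+12\alpha'.
\]
In case (i), permuting the colours on the cluster of $v$ shows that
$\alpha=\alpha'$. For (ii), \eqref{eq:pos} gives
\[
2\alpha+2\alpha'=\E_0\Big[\mathbf1[h_v=h_w=1]\prod_{f\in H}K_f\Big]\geq0,
\]
so $2z(H)-z(H+e)=12(\alpha+\alpha')\geq0$. For (iii), condition on the colour of
the shared vertex; by symmetry this changes neither factor.

For (iv), the averaging operator with kernel $K$ has eigenvalue $1/2$ on
constants and $-1/2$ on their orthogonal complement. A path of three edges
therefore contributes $K/4$. The graph $N$ consists of one edge and two such
paths in parallel, and $K^2=1$ pointwise. Hence $z(N)=\E_0[K_e]/16=1/32$.
\end{proof}

\subsection{Comparison with the random-cluster model}

A \emph{random-cluster measure} on a finite graph, with \emph{odds} $y_e>0$,
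gives an edge set $H$ probability proportional to $4^{k(H)}\prod_{e\in H}y_e$.
Edges of $H$ are \emph{open}, other edges are \emph{closed}, and $H_e$ is the
indicator that $e$ is open. We use the following facts.
\begin{description}
\item[(R1)] Given all other edges, $e$ is open with probability $y_e/(1+y_e)$
if its endpoints are connected, and $y_e/(4+y_e)$ otherwise. Conditioning on
the states of some edges gives the random-cluster measure of the graph with the
open ones contracted and the closed ones deleted.
\item[(R2)] Increasing functions are positively correlated (the FKG
inequality). The measure increases stochastically when vertices are identified,
or when an edge is conditioned to be open rather than
closed~\cite[Chapter~3]{grimmett}.
\item[(R3)] (Holley's criterion~\cite[Theorem~4.8]{ghm}.) Let $\mu,\mu'$ be
distributions on the subsets of a finite set, with $\mu'$ of full support.
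Suppose that $\mu(H_e\mid\zeta)\leq\mu'(H_e\mid\zeta')$ for every $e$ and all
feasible configurations $\zeta\subseteq\zeta'$ of the other elements. Then
$\mu'$ stochastically dominates $\mu$.
\item[(R4)] The critical odds on $\Z^2$ are $y=2$~\cite{bdc}. For constant odds
$y<2$ there is $c>0$ such that, in $B_r(0)$ with its boundary vertices
identified, the origin is connected to the boundary with probability at most
$e^{-cr}$~\cite{drt}.
\end{description}

Let $\Gamma$ be a finite subgraph of $\Z^2$ containing $G$, and let $\phi$ be
its random-cluster measure with all odds equal to $2$. Writing
$r(H)=|V(\Gamma)|-k(H)$, we have
\begin{equation}\label{eq:gamma}
\rho_G(H)\propto\phi(H)\gamma(H),\qquad
\gamma(H)=t^{|H|}\,z(H)\,2^{-|H|}\,4^{r(H)}\,\mathbf1[H\subseteq E(G)] .
\end{equation}
By Lemma~\ref{lem:ratio}, the function $\gamma$ is non-negative and
\emph{decreasing}, and it is multiplicative over edge sets that share at most
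one vertex. For the set $N$ in that lemma,
\begin{equation}\label{eq:domino}
\gamma(N)\leq2^{-5}\,2^{-7}\,4^{5}=1/4 .
\end{equation}

\section{Coupling two free instances}\label{sec:free}

By \eqref{eq:gamma} and the FKG inequality, $\rho_G$ is dominated by the
critical measure $\phi$. In this section we use \eqref{eq:domino} to get
exponential bounds. We begin with a general estimate.

\begin{lemma}\label{lem:cov}
There is $c_0\in(0,1]$ such that the following holds for every random-cluster
measure $\psi$ with odds in $[1,2]$ and every increasing function $F$.
\begin{enumerate}
\item $\Cov(F,H_e)\geq\frac15\sum_{H\not\ni e}\psi(H)\,(F(H+e)-F(H))$.
\item Suppose that $e$ and $f$ lie on a cycle of length at most $12$, in which
all vertices but at most one have degree at most $4$. Then
$\Cov(F,H_f)\geq c_0\Cov(F,H_e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R1), any prescribed states of $n$ edges have probability at least $5^{-n}$.
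Let $p=\psi(H_e)\geq1/5$. By (R2),
\begin{align*}
\Cov(F,H_e)&=p(1-p)\big(\psi(F\mid H_e=1)-\psi(F\mid H_e=0)\big)\\
&\geq p(1-p)\,\psi\big(F(H+e)-F(H)\mid H_e=0\big),
\end{align*}
which gives (i).

For (ii) we may assume $e\neq f$. Condition on $H_e$ and apply the FKG
inequality to the two conditional measures. This gives
\[
\Cov(F,H_f)\geq\Cov\big(\psi(F\mid H_e),\psi(H_f\mid H_e)\big)
=\frac{\Cov(F,H_e)\Cov(H_e,H_f)}{\Var(H_e)} .
\]
It remains to bound $\Cov(H_e,H_f)$ from below. This equals $\Cov(F_0,H_f)$,
where the increasing function $F_0$ is the conditional probability that $e$ is
open given all other edges. Consider the event that the edges of the cycle
other than $e,f$ are open, and that all other edges at its non-exceptional
vertices are closed. This event involves at most $48$ edges. On it, opening
$f$ connects the endpoints of $e$, which were not connected before, and so
raises $F_0$ by at least $1/5$. By (i), $\Cov(H_e,H_f)\geq5^{-50}$.
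\end{proof}

Multiplying the odds of $e$ by $1-\varepsilon$ will be called \emph{lowering $e$
by $\varepsilon$}. It replaces $\psi(F)$ by
\begin{equation}\label{eq:tilt}
\psi(F)-\frac{\varepsilon\Cov_\psi(F,H_e)}{1-\varepsilon\psi(H_e)} .
\end{equation}
Partition $\Z^2$ into the \emph{tiles} $\{3i,3i+1,3i+2\}\times\{2j,2j+1\}$. The
seven \emph{inner edges} of a tile form a copy of $N$, and any two of them lie
on a common cycle. When some edges have been conditioned, a tile is
\emph{intact} if its inner edges are in $\Gamma$ and are unconditioned, and at
most one of its vertices meets an edge conditioned to be open.

\begin{lemma}\label{lem:strict}
There is $\varepsilon_0\in(0,1/2]$ with the following property. Condition on
states of some edges of $\Gamma$ that have positive probability under $\rho_G$.
Let $\calE$ consist of one inner edge from each of a collection of intact
tiles. Obtain $\psi$ from $\phi$ by lowering each edge of $\calE$ by at most
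$\varepsilon_0$. Then, under this conditioning, $\psi$ stochastically dominates
$\rho_G$.
\end{lemma}

\begin{proof}
Fix $e\in\calE$, and condition further on feasible states of the other edges of
$\calE$. The tile of $e$ remains intact. Let $\phi'$ and $\rho'$ be the resulting
versions of $\phi$ and $\rho_G$. We claim that
\begin{equation}\label{eq:gain}
\rho'(H_e)=\phi'(H_e)+\frac{\Cov_{\phi'}(\gamma,H_e)}{\phi'(\gamma)}\leq\phi'(H_e)-\varepsilon_0
\end{equation}
for an absolute constant $\varepsilon_0$.

Let $N$ be the set of inner edges of the tile, and let $N^+$ be the set of
unconditioned edges meeting the tile, so $|N^+|\leq17$. For $\zeta\subseteq N^+$
put $g(\zeta)=\phi'(\gamma\mid H\cap N^+=\zeta)$. By (R2), $g$ is decreasing, so
$g(\emptyset)\geq\phi'(\gamma)$. If $N^+\setminus N$ is closed, then $N$ shares at
most one vertex with the other open edges. Opening $N$ then leaves the law of
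the other edges unchanged, and multiplies $\gamma$ by $\gamma(N)$. Hence
$g(N)\leq g(\emptyset)/4$ by \eqref{eq:domino}.

Open the edges of $N$ one at a time. At some step, say when $e'$ is opened, $g$
drops by at least $\frac3{28}\phi'(\gamma)$. Lemma~\ref{lem:cov}(i), applied to
$-g$, gives $\Cov(-g,H_{e'})\geq\frac3{28}5^{-18}\phi'(\gamma)$.
Lemma~\ref{lem:cov}(ii) gives the same bound for $e$, with an extra factor $c_0$.
Since $\Cov(g,H_e)=\Cov(\gamma,H_e)$, this proves \eqref{eq:gain}.

By \eqref{eq:tilt}, lowering $e$ by at most $\varepsilon_0$ reduces $\phi'(H_e)$
by at most $\varepsilon_0$. So (R2) and (R3) show that the marginal of $\psi$ on
$\calE$ dominates that of $\rho_G$. Once the states on $\calE$ are given, $\psi$
agrees with $\phi$, which dominates $\rho_G$ because $\gamma$ is decreasing.
Together with (R2), this extends the domination to all edges.
\end{proof}

Let $W$ be a finite union of tiles, and let $E_W$ be the set of lattice edges
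meeting $W$. Form the graph $\widehat W$ with edge set $E_W$ by identifying all
vertices outside $W$ to a single vertex $\partial$. \emph{Mark} the central inner
edge of each tile. Put $\varepsilon=c_0\varepsilon_0/2$, and let $\psi_W$ be the
random-cluster measure on $\widehat W$ with odds $2$, except that every marked
edge is lowered by $\varepsilon$.

\begin{lemma}\label{lem:sub}
There are $C_1,c_1>0$ such that
$\psi_W(v\leftrightarrow\partial)\leq C_1e^{-c_1d(v,W^c)}$ for all $W$ and $v\in W$.
\end{lemma}

\begin{proof}
Let $\calA$ be the indicator of $v\leftrightarrow\partial$, and write
$1-\varepsilon=e^{-b}$. For $\delta\in(0,b)$ and $s\in[0,1]$, give marked edges
odds $2e^{-b(1-s)-\delta s}$ and all other edges odds $2e^{-\delta s}$. The
derivative in $s$ of the expectation of $\calA$ is
\[
(b-\delta)\sum_{f\text{ marked}}\Cov(\calA,H_f)-\delta\sum_{e\text{ unmarked}}\Cov(\calA,H_e).
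\]
Assign each unmarked edge $e$ to the marked edge $f$ of a tile of $W$ that it
meets. At most $16$ edges are assigned to each $f$. Two adjacent tiles span a
$2$-connected graph, and so does a tile on the boundary of $W$ together with
$\partial$. Hence Lemma~\ref{lem:cov}(ii) applies to $e$ and $f$. The derivative
is therefore non-negative if $b-\delta\geq16\delta/c_0$. For such a $\delta$,
$\psi_W(\calA)$ is at most the corresponding probability with constant odds
$2e^{-\delta}$. Now apply (R2) and (R4).
\end{proof}

\begin{lemma}\label{lem:couple}
Let $G_1,G_2$ be free instances with the same edges in $E_W$. Let $H_i$ have law
$\rho_{G_i}$, conditioned on any feasible states of the edges outside $E_W$.
There is a coupling of $H_1$ and $H_2$, with a random set $U\subseteq W$, such
that the following hold.
\begin{enumerate}
\item No edge of $H_1\cup H_2$ joins $U$ to its complement. Given $U$ and the
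states of the edges not inside $U$, both $H_1$ and $H_2$ have law
$\rho_{G_1[U]}$ inside $U$.
\item $\Pr(v\notin U)\leq C_1e^{-c_1d(v,W^c)}$ for every $v\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We reveal edges of $E_W$ one at a time. Let $J$ be the set of revealed edges of
$E_W$ that lie in $H_1\cup H_2$. A vertex is \emph{reached} if it is $\partial$
or is connected to $\partial$ by $J$. At each step choose an unrevealed edge
$e$ with a reached endpoint. Let $p_i$ be the conditional probability that
$e\in H_i$, given what has been revealed of $H_i$. Reveal $e$ in both sets using
one uniform variable, so that $e$ joins $J$ with probability $\max(p_1,p_2)$.
Stop when no such edge is left, and let $U$ be the set of unreached vertices.
Then (i) follows from Lemma~\ref{lem:markov}(i).

We impose one rule on the order. A tile is \emph{fresh} if none of its vertices
is reached. When the first vertex of a tile is reached, the tile becomes
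\emph{active} for one step, and in that step we reveal one of its inner edges at
that vertex. At most one tile is active at a time. Fresh and active tiles are
intact for each of $H_1$, $H_2$ and $J$.

At any stage, let $\psi$ be the random-cluster measure on $\widehat W$ with odds
$2$, except that the marked edges of fresh and active tiles are lowered by
$\varepsilon$, conditioned to agree with $J$ on the revealed edges. Let $\calA$ be
the indicator of $v\leftrightarrow\partial$, and put $\Phi=\psi(\calA)$.
Initially $\Phi=\psi_W(\calA)$, and at the end $\Phi=\mathbf1[v\notin U]$. By
Lemma~\ref{lem:sub}, it suffices to prove that $\Phi$ is a supermartingale. Write
$\Phi'$ for its value after the next step.

Suppose that no tile is active. The step does not change the set of lowered
edges, so $\Phi'=\psi(\calA\mid H_e)$, which is increasing in the state of $e$.
Lemma~\ref{lem:strict} and (R2) give $\max(p_1,p_2)\leq\psi(H_e)$. Hence
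$\E[\Phi']\leq\Phi$.

Now suppose that a tile is active, with marked edge $f$, so that $e$ is one of
its inner edges. Let $\psi^\circ$ be $\psi$ without the lowering of $f$. Then
$\Phi'=\psi^\circ(\calA\mid H_e)$. Apply Lemma~\ref{lem:strict} with the marked
edges of fresh tiles lowered by $\varepsilon$, and with $e$ lowered by
$\varepsilon_0$. By (R2) and \eqref{eq:tilt},
\[
\max(p_1,p_2)\leq\psi^\circ(H_e)-\varepsilon_0\Var_{\psi^\circ}(H_e).
\]
Using Lemma~\ref{lem:cov}(ii), and then \eqref{eq:tilt} again, we obtain
\[
\E[\Phi']\leq\psi^\circ(\calA)-\varepsilon_0\Cov_{\psi^\circ}(\calA,H_e)
\leq\psi^\circ(\calA)-2\varepsilon\Cov_{\psi^\circ}(\calA,H_f)\leq\Phi .\qedhere
\]
\end{proof}

Take $G_1=G_2$, and let $W$ be the union of the tiles contained in $B_{r-1}(v)$.
We find that there is $C_2$ such that, in every free instance,
\begin{equation}\label{eq:Hdecay}
\Pr\big(\text{the cluster of $v$ in $H$ reaches distance $r$ from $v$}\big)\leq C_2e^{-c_1r},
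\end{equation}
even conditionally on the edges of $H$ that do not meet $B_r(v)$. By
Lemma~\ref{lem:markov}(ii),
\begin{equation}\label{eq:omegadecay}
\Pr(v\leftrightarrow w\text{ in }\omega)\leq C_2e^{-c_1d(v,w)} .
\end{equation}

\section{Instances with pinned vertices}\label{sec:pinned}

Formula~\eqref{eq:gamma} need not hold when vertices are pinned, but $\omega$
and $H$ are still defined. We show that their clusters remain small away from
the pinned vertices. A boundary of length $L$ changes probabilities by a factor
$e^{O(L)}$, so it can sustain only clusters of volume $O(L)$. Such a cluster is
thin in many rows, and each of these rows gives a chance of stopping it.

Let $m\geq3$ be a constant, to be fixed in Lemma~\ref{lem:volume}. Call a cluster
\emph{large} if its diameter is at least $m$, and \emph{small} otherwise. Put
\[
A=H\cup\{\text{edges of large clusters of }\omega\}.
\]
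The point of this definition is that $A$ is local: its restriction to a region
depends only on the colours and the auxiliary variables within distance $m$.
For $L\geq m$ let $T=[-L,L]\times[0,L]$. Let $\calC$ be the set of vertices
joined to the top row of $T$ by a path of $A$ inside $T$, including the top row
itself.

\begin{lemma}\label{lem:volume}
There is a choice of $m$ such that, in every free instance,
$\Pr(|\calC|\geq ML)\leq2e^{-ML/m^2}$ for all $L\geq m$ and $M\geq16m^2$.
\end{lemma}

\begin{proof}
For $x\in m\Z^2$, let $\calD_x$ be the event that $H$ contains a path of
diameter at least $m$ inside $B_{5m}(x)$. Let $\calO_x$ be the event that
$\omega$ contains such a path inside $B_{3m}(x)$. Call $x$ \emph{bad} if either
event occurs.

Suppose that the cluster in $A$ of some $v\in B_m(x)$ reaches distance $m$ from
$v$. Then $x$ is bad. Indeed, there is a witnessing path in $B_{2m}(x)$. If it
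uses an edge of a large cluster of $\omega$ then $\calO_x$ occurs, and
otherwise $\calD_x$ occurs.

Let $\Sigma\subseteq m\Z^2$ be a finite set of points at mutual distance at least
$13m$. We claim that
\begin{equation}\label{eq:product}
\Pr\Big(\bigcap_{x\in\Sigma}\calD_x\Big)\leq\delta^{|\Sigma|},\qquad
\Pr\Big(\bigcap_{x\in\Sigma}(\calO_x\setminus\calD_x)\Big)\leq\delta^{|\Sigma|},
\end{equation}
where $\delta=O(m^4e^{-c_1m})$. The first bound follows from the conditional form
of \eqref{eq:Hdecay}. For the second, let $U_x$ be the set of vertices of
$B_{4m}(x)$ that are not connected in $H$ to the outside of that ball. If
$\calD_x$ fails then $U_x\supseteq B_{3m}(x)$. The value of $U_x$ is determined
by the edges of $H$ not inside it. By Lemma~\ref{lem:markov}(i), given the sets
$U_x$, the triples on the graphs $G[U_x]$ are independent and have their free
laws. Now apply \eqref{eq:omegadecay} in each of them.

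Partition $\Z^2$ into the cells $x+\{0,\ldots,m-1\}^2$, $x\in m\Z^2$, and suppose
that $\calC$ meets exactly $n\geq16L$ cells. These form a connected set
containing the cell of $(0,L)$, and there are at most $C_0^n$ such sets for an
absolute constant $C_0$. At most $8L$ of the cells contain a vertex of $\calC$
within distance $m-1$ of the top row, and all the others belong to bad points.
Sort these bad points into the $169$ residue classes modulo $13m$, and by whether
$\calD_x$ occurs. This gives a set $\Sigma$ of size at least $n/676$ for which one
of the two events in \eqref{eq:product} occurs. So $\calC$ meets exactly $n$
cells with probability at most $2(2C_0)^n\delta^{n/676}$, which is at most
$e^{-n}$ if $m$ is large enough. Finally, sum over $n\geq ML/m^2$.
\end{proof}

The next lemma lets us treat $\lambda=0$ together with $\lambda>0$. See
\cite{abcms} for related extension properties.

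\begin{lemma}\label{lem:fill}
Consider a rectangle with at least two rows and two columns, and assign
arbitrary colours to any of its outside neighbours. The rectangle can be
coloured so that no lattice edge meeting it is monochromatic.
\end{lemma}

\begin{proof}
Each vertex has at least as many available colours as it has neighbours in the
rectangle. A $2$-connected graph that is neither complete nor an odd cycle can
be properly coloured from any such lists~\cite{ert}.
\end{proof}

\begin{lemma}\label{lem:pinned}
There are $C_3,c_3>0$ such that the following holds in every instance. If
$L\geq m$ and no vertex of $B_{L+m+3}(v)$ is pinned, then the cluster of $v$ in
$A$ reaches distance $L$ from $v$ with probability at most $C_3e^{-c_3L}$.
\end{lemma}

\begin{proof}
Translate $v$ to the origin. A path to distance $L$ crosses one of the four
rotations of $T$ in the short direction. By symmetry it suffices to bound the
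probability that $\calC$ meets row $0$.

\smallskip
\noindent\emph{Step 1: $\calC$ has volume $O(L)$.}
Let $T^+$ be the set of vertices within distance $m$ of $T$, and let $D$ be the
ring of width two around $T^+$. Condition on all colours outside $T^+\cup D$.
The ring is a union of four rectangles to which Lemma~\ref{lem:fill} applies in
turn. So, for any colouring of $T^+$, the total weight of the edges meeting $D$,
summed over the colourings of $D$, lies between $1$ and $4^{|D|}$. Hence the law
of the colours on $T^+$ is at most $4^{|D|}=e^{O(L)}$ times their law in the free
instance $G[T^+]$. As $A$ is local, the same comparison holds for $\calC$. By
Lemma~\ref{lem:volume} there is a constant $M$ such that
\begin{equation}\label{eq:thin}
\Pr(|\calC|\geq ML)\leq2e^{-L}.
\end{equation}

\smallskip
\noindent\emph{Step 2: exploring row by row.}
For $j=L,L-1,\ldots,0$, let $\calF_j$ be generated by
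\begin{itemize}
\item all colours in rows $j$ and above,
\item the bits $X_e,Y_e$ of the edges within those rows, and
\item the sets $\eta_S$ for which $S$ lies in rows $j+1$ and above.
\end{itemize}
Let $\omega_j$ be the restriction of $\omega$ to rows $j$ and above. Let $A_j$
consist of the mixed edges of $H$ within those rows, the edges of large clusters
of $\omega_j$, and the sets $\eta_S$ for clusters $S$ of $\omega_j$ that avoid row
$j$. Then $A_j\subseteq A$. Define $\calC_j\subseteq\calC$ in the same way as
$\calC$, but using $A_j$. Let $\calP_j$ be the collection of small clusters of
$\omega_j$ that meet both $\calC_j$ and row $j$. Let $F_j$ be the set of vertices
in row $j$ that belong to $\calC_j$ or to a member of $\calP_j$. All of these
objects are $\calF_j$-measurable.

For $j\geq1$, say that row $j$ \emph{stops} the exploration if
\begin{enumerate}
\item[(a)] each vertex of $F_j$ differs in hue from the vertex below it, and the
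edge $e$ between them has $Y_e=0$; and
\item[(b)] $\eta_S=\emptyset$ for every $S\in\calP_j$.
\end{enumerate}
This event is $\calF_{j-1}$-measurable. We claim that it implies
$\calC=\calC_j$, so that $\calC$ misses row $0$.

Otherwise some edge $e\in A\setminus A_j$ has an endpoint in $\calC_j$. By (a),
$e$ does not lead down from row $j$. So $e$ lies within rows $j$ and above. As
$e\notin A_j$, it belongs to a small cluster $S$ of $\omega_j$ that meets row $j$.
Thus $S\in\calP_j$. By (a), $S$ is a whole cluster of $\omega$, and then (b) gives
$e\notin A$. This contradiction proves the claim.

\smallskip
\noindent\emph{Step 3: a thin row may stop the exploration.}
Condition on $\calF_j$, and suppose that $|F_j|\leq k$. Take the columns of the
vertices in $F_j$, together with the adjacent columns, and split them into
maximal intervals. Each interval, in rows $j-1,j-2,j-3$, forms a \emph{patch}.
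The patches are mutually non-adjacent, contain no pinned vertex, and have at
most $9k$ vertices in total.

Condition also on all colours outside the patches. We colour the top row of a
patch first. A vertex below $F_j$ is offered the two colours of the opposite hue.
Any other vertex is offered the colours that differ from those of its neighbours
outside the patch. The two ends of the row are not below $F_j$, so every vertex
is offered at least two colours, and we can colour the row properly from left
to right. Lemma~\ref{lem:fill} then colours the other two rows.

The resulting colouring of the patches meets no monochromatic edge, so its
conditional probability is at least $4^{-9k}$. It satisfies the condition on hues
in (a). The bits $Y_e$ in (a) and the sets $\eta_S$ in (b) are independent of the
colours and of $\calF_j$. Moreover $\calP_j$ has at most $k$ members, each with at
most $2m^2$ edges. Hence row $j$ stops the exploration with conditional
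probability at least
\[
\theta(k)=4^{-9k}\,2^{-k}\,2^{-2m^2k}.
\]

\smallskip
\noindent\emph{Step 4: there are many thin rows.}
Every vertex of $F_j$ is within distance $m$ of $\calC$, so
$\sum_j|F_j|\leq(2m+1)^2|\calC|$. Put $k=2(2m+1)^2M$. If $|\calC|<ML$, then at
least $L/2$ of the rows $1,\ldots,L$ satisfy $|F_j|\leq k$. Apply Step~3 at the
successive rows with this property. Together with \eqref{eq:thin}, this gives
\[
\Pr(\calC\text{ meets row }0)\leq2e^{-L}+(1-\theta(k))^{L/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

If $d(x)=\infty$ the instances coincide and there is nothing to prove. Otherwise
put $L_x=\lfloor d(x)/10\rfloor$. By taking $C$ large, we may assume that
$L_x\geq m+4$ for every $x\in\Lambda$. Define
\[
W_i=\bigcup_{x\in\Lambda}B_{iL_x}(x).
\]
No vertex of $W_9$ is pinned, and $G$ and $G'$ agree on $W_9$.

Consider the instance $I$. Let $\calG$ be the event that, for every $x\in\Lambda$
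and $v\in B_{8L_x}(x)$, the cluster of $v$ in $A$ does not reach distance $L_x$
from $v$. On $\calG$ the same is true of the clusters of $v$ in $H$ and in
$\omega$. By Lemma~\ref{lem:pinned},
\begin{equation}\label{eq:good}
\Pr(\calG^c)\leq\Delta:=\sum_{x\in\Lambda}(16L_x+1)^2\,C_3e^{-c_3L_x}.
\end{equation}

\smallskip
\noindent\emph{Removing the influence of the boundary on the shades.}
Let $U_1$ be the set of vertices of $W_8$ that are not connected in $\omega$ to the
complement of $W_8$. Condition on $U_1$, on the colours outside it, and on
$\omega$ outside $G[U_1]$. No edge leaving $U_1$ is in $\omega$, so by
\eqref{eq:es} the weight of such an edge depends only on hues. The calculation
leading to \eqref{eq:triple} therefore applies inside $U_1$. The triple on
$G[U_1]$ has the free law, reweighted by a function of the hues of the vertices
adjacent to the complement of $U_1$. Given this triple, $\tau$ takes an
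independent uniform value on each cluster of $\omega$ in $U_1$. On $\calG$ we have
$U_1\supseteq W_7$.

\smallskip
\noindent\emph{Removing the influence of the boundary on the hues.}
Suppose that $U_1\supseteq W_7$, so that the reweighting involves no vertex of
$W_6$. Let $U_2$ be the set of vertices of $W_6$ that are not connected in $H$ to
the complement of $W_6$. Condition further on $U_2$ and on the edges of $H$ in
$G[U_1]$ that are not inside $U_2$. By Lemma~\ref{lem:markov}(i), the triple on
$G[U_2]$ has the free law of $G[U_2]$. On $\calG$ we have $U_2\supseteq W_5$.

Thus the law of the triple on $G[W_2]$ is within $\Delta$, in total variation, of
a mixture of the laws that it has in free instances $G[U_2]$ with
$U_2\supseteq W_5$. The same is true for $I'$.

\smallskip
\noindent\emph{Comparing the free instances.}
Let $W$ be the union of the tiles that meet $W_3$. Any two of the free instances
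just obtained have the same edges in $E_W$. Apply Lemma~\ref{lem:couple} to them.
The set $U$ contains $W_2$ except with probability at most
\[
\Delta'=\sum_{x\in\Lambda}(4L_x+1)^2\,C_1e^{-c_1L_x}.
\]
By Lemma~\ref{lem:markov}(i), the two triples can be made equal on $G[U]$. Hence
the laws of the triple on $G[W_2]$ under $I$ and $I'$ are within
$2\Delta+\Delta'$ of each other.

\smallskip
\noindent\emph{Recovering the colours.}
Define a colouring $\widetilde\sigma$ of $\Lambda$ by keeping the hues and giving
$\tau$ an independent uniform value on each cluster of $\omega\cap G[W_2]$. Its
law is determined by the law of the triple on $G[W_2]$. We can couple
$\widetilde\sigma$ with $\sigma_\Lambda$ so that they agree whenever all clusters
of $\omega$ meeting $\Lambda$ lie in $W_2$, since these clusters then lie in
$U_1$. This is the case on $\calG$. The same applies to $I'$, and so
\[
\dtv(\pi_{I,\Lambda},\pi_{I',\Lambda})\leq4\Delta+\Delta'\leq C\sum_{x\in\Lambda}e^{-c\,d(x)}
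\]
for suitable absolute constants $C$ and $c$.\qed

\section{Proofs of Corollaries~\ref{cor:four} and~\ref{cor:five}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
For two boundary configurations on $\partial R$ we have
$d(x)\geq d(x,\partial R)-1$. So Theorem~\ref{thm:main} gives weak spatial mixing,
and hence uniqueness. Let $f$ and $f'$ be functions bounded by $1$ that depend on
the colours in disjoint finite sets $\Lambda$ and $\Lambda'$. Pin $\Lambda'$ and
the boundary of a large box. The theorem then gives
\[
|\Cov(f,f')|\leq2C|\Lambda|e^{-c\,d(\Lambda,\Lambda')}.
\]
This proves (i). Part (ii) follows from (i) and the theorem of Martinelli,
Olivieri and Schonmann stated in the introduction.

For (iii) we use the standard reduction from counting to local
marginals~\cite{weitz}. Let $Z(G)$ be the partition function of a free instance
with $n$ vertices. Deleting edges one at a time expresses $Z(G)/4^n$ as a product
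of at most $2n$ ratios of the form
\[
\frac{Z(G_1)}{Z(G_1-vw)}=1-(1-\lambda)\,\pi_{G_1-vw}(\sigma_v=\sigma_w).
\]
We have $Z(G_1)=4^n\sum_Ha^{|H|}(1-a)^{|E(G_1)\setminus H|}z(H)$, and all terms are
non-negative. So each ratio is at least $1-a\geq1/2$. By Theorem~\ref{thm:main},
restricting $G_1-vw$ to a ball of radius $r=O(\log(n/\varepsilon))$ about $v$
changes the ratio by at most $\varepsilon/(10n)$. In that ball the ratio can be
computed exactly by a row-to-row transfer matrix, in time $e^{O(r)}$, which is
polynomial in $n/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:five}]
Consider a $q$-colour instance and two colours, say $1$ and $2$. Condition on the
positions and colours of all vertices whose colour is not in $\{1,2,3,4\}$, and
delete these vertices. What remains is a four-colour instance on a subgraph.
Exchanging colours $1$ and $2$ in a sample gives a sample from the instance in
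which they are exchanged on the pinned vertices. Apply Theorem~\ref{thm:main} to
this pair of instances, and average over the conditioning. It follows that the
exchange moves the marginal on $\Lambda$ by at most
$C\sum_{x\in\Lambda}e^{-c\,d(x)}$, where $d(x)$ is the distance to the nearest
pinned vertex.

Pinning the boundary of a box whose size tends to infinity shows that $\mu$ is
invariant under every transposition of colours. Pinning $y$ as well shows that
the $q$ numbers $\mu(\sigma_x=i\mid\sigma_y)$ differ from each other, and hence
from $1/q$, by at most $Ce^{-c\,d(x,y)}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:false}}

For $q=4$ and $\lambda=0$, let $R$ be a horizontal path. Give colour $3$ to the
boundary vertices above it and at its right end, and colour $4$ to those below
it. The path must alternate between colours $1$ and $2$. Changing the boundary
vertex at its left end from $1$ to $2$ changes the colour of every vertex of $R$.

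For $q=3$, let $P=\{(i,j):i+2j\equiv0\pmod5\}$. Each vertex outside $P$ has
exactly one neighbour in $P$, and $\Z^2\setminus P$ is the square--octagon
lattice. Let $R=B_n(0)\setminus P$. Let $\calB$ give colour $3$ to the boundary
vertices in $P$, and colour $1$ or $2$ to the other boundary vertices according as
they are even or odd. Obtain $\calB'$ by exchanging colours $1$ and $2$.

Let $D$ be the set of vertices of $R$ with colour $3$ under $\pi_\calB$. Given $D$,
exchange colours $1$ and $2$ on the odd vertices. The colouring of $R\setminus D$
becomes a ferromagnetic Ising model with plus boundary condition, in which an
edge $vw$ has weight $1-a+a\tau_v\tau_w$. Write $Z_D$ for its partition function.
The weight of $D$ is $\lambda^{|D|+e(D)}Z_D$, where $e(D)$ counts the edges inside
$D$.

A vertex $v\in R\setminus D$ has at most three neighbours outside $P\cup D$. Expand
the product over these edges, and use Griffiths' first inequality (expectations
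of products of spins are non-negative). This gives
\[
Z_D/Z_{D+v}\geq2(1-a)^3\geq1/4 .
\]
So the probability that $v\in D$, given the rest of $D$, is at most $4\lambda$.
Given $D$, the Edwards--Sokal edges of the Ising model dominate independent bond
percolation with parameter $(1-\lambda)/(1+\lambda)$. The open subgraph therefore
dominates independent site--bond percolation on the square--octagon lattice, with
parameters that tend to $1$ as $\lambda\to0$.

By the Peierls argument, for all small $\lambda$ and every $n$, the vertex
$x=(1,0)$ is connected to the outer boundary with probability at least $1/2$.
Hence $\pi_\calB(\sigma_x=2)-\pi_\calB(\sigma_x=1)\geq1/2$. Since
$\pi_{\calB'}(\sigma_x=2)=\pi_\calB(\sigma_x=1)$, the two marginals at $x$ are at
distance at least $1/2$. However, $\calB$ and $\calB'$ differ at only $O(n)$
vertices, each at distance at least $n$ from $x$. Strong spatial mixing on all
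regions would bound the distance between the marginals by $O(ne^{-cn})$, which is
a contradiction for large $n$.\qed

\end{document}
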